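\documentclass[12pt, reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\usepackage[colorlinks,linkcolor=red,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\sq}{\sqrt{-1}}
\newcommand{\p}{\partial}
\newcommand{\bp}{\bar\partial}
\newcommand{\ddb}{\sq\,\p\bp}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\cV}{\mathcal V}
\newcommand{\cT}{\mathcal T}
\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}
\newcommand{\Om}{\Omega}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}

\title{A Calabi-Yau theorem for K\"ahler fibrations}
\author{Claude}
\date{Autonomous unpublished manuscript}

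\begin{document}

\begin{abstract}
We prove a Calabi-Yau theorem for fibrations, with a sharp numerical criterion for solvability. Let $\pi:X\to(B,\omega)$ be a holomorphic submersion of compact K\"ahler manifolds, with $n$-dimensional base and $m$-dimensional fibres, and let $\alpha$ be a relatively K\"ahler class. Given a volume form $\nu$, the equation
$$\chi^{m+1}\wedge\pi^*\omega^{n-1}=c\,\nu$$
has a smooth fibrewise K\"ahler solution $\chi\in\alpha$ with $c>0$ if and only if $\int_Y\alpha^{\dim Y-n+1}\wedge\pi^*\omega^{n-1}>0$ for every subvariety $Y$ dominating $B$. The solution is unique. Over a curve this combines the theorems of Yau and Demailly-P\u aun. On projective bundles it is a fully nonlinear counterpart of the prescribed Hermitian-Yang-Mills tensor theorem. We also obtain a min-max formula for the horizontal mean curvature that allows transcendental classes and singular fibres.
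\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Yau's solution of the Calabi conjecture \cite{Yau78} shows that, on a compact K\"ahler manifold $X$ of dimension $N$, the equation
\begin{equation}\label{CY}
\chi^N=c\,\nu
\end{equation}
has a unique K\"ahler solution in each K\"ahler class, for each volume form $\nu$. The classes in which it can be solved were determined by Demailly and P\u aun \cite{DP04} in terms of intersection numbers with subvarieties.

For a holomorphic vector bundle $E$ over a compact K\"ahler manifold $(B,\omega)$, the Donaldson-Uhlenbeck-Yau theorem \cite{Don85,UY86} relates the Hermitian-Yang-Mills tensor $\Lambda_\omega(\sq R^h)$ to slopes of sheaves. Wang, Yang and Yau \cite{WYY26} recently proved that
\begin{equation}\label{PHYM}
\Lambda_\omega\left(\sq R^h\right)=P
\end{equation}
is uniquely solvable for every positive-definite $P$, as soon as some metric on $E$ has positive Hermitian-Yang-Mills tensor. By Li, Zhang and Zhang \cite{LZZ21}, this hypothesis means that the minimal Harder-Narasimhan slope $\mu_{\min}(E)$ is positive. Equation \eqref{PHYM} was proposed as a vector bundle analogue of \eqref{CY}. Our aim is to turn this analogy into a single theorem, in which the bundle is replaced by an arbitrary smooth family of compact K\"ahler manifolds.

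Let $\pi:X\to B$ be a surjective holomorphic map of connected compact K\"ahler manifolds, with $\dim B=n\geq1$ and $\dim X=m+n$. We call $\pi$ a \emph{K\"ahler fibration} if it is a submersion with connected fibres. Fix a K\"ahler form $\omega$ on $B$, and denote its pull-backs by $\omega$ too. A class $\alpha\in H^{1,1}(X,\R)$, or a smooth form $\chi\in\alpha$, is \emph{relatively K\"ahler} if it becomes K\"ahler after a large multiple of $\omega$ is added. For a form on a K\"ahler fibration, this just says that it is positive on the fibres. The \emph{horizontal mean curvature} of such a form, defined on the set $X^\circ$ of regular points of $\pi$, is
\begin{equation}\label{Hdef}
H(\chi)=\frac{n}{m+1}\cdot\frac{\chi^{m+1}\wedge\omega^{n-1}}{\chi^m\wedge\omega^n}.
\end{equation}
If $X=\PP(E)$ and $\chi$ is the curvature of the metric on $\cO(1)$ induced by a Hermitian metric on $E$, then $H(\chi)$ is the Hermitian-Yang-Mills tensor evaluated on unit vectors. An irreducible analytic subvariety $Y\subseteq X$ is \emph{dominant} if $\pi(Y)=B$. If $\dim Y=q+n$, its \emph{slope} is
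\begin{equation}\label{slope}
\mu_\alpha(Y)=\frac{n}{q+1}\cdot\frac{\int_Y\alpha^{q+1}\wedge\omega^{n-1}}{\int_Y\alpha^q\wedge\omega^n}.
\end{equation}
The denominator is positive. Volume forms will always be smooth and strictly positive. Here is the main theorem.

\begin{thm}\label{main}
Let $\pi:X\to(B,\omega)$ be a K\"ahler fibration, $\alpha$ a relatively K\"ahler class, and $\chi_0\in\alpha$ a smooth form. The following are equivalent.
\begin{enumerate}
\item $\mu_\alpha(Y)>0$ for every dominant subvariety $Y\subseteq X$.
\item $\alpha$ contains a relatively K\"ahler form with positive horizontal mean curvature.
\item For every volume form $\nu$ on $X$ there are a unique relatively K\"ahler form $\chi\in\alpha$ and a unique constant $c>0$ with
\begin{equation}\label{eq0}
\chi^{m+1}\wedge\omega^{n-1}=c\,\nu.
\end{equation}
\item For every volume form $\nu$ and every $\lambda>0$ there is a unique $\phi\in C^\infty(X,\R)$ such that $\chi=\chi_0+\ddb\phi$ is relatively K\"ahler and
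\begin{equation}\label{eq1}
\chi^{m+1}\wedge\omega^{n-1}=e^{\lambda\phi}\nu.
\end{equation}
\end{enumerate}
\end{thm}

When $n=1$, equations \eqref{eq0} and \eqref{eq1} are those of Yau and Aubin \cite{Yau78,Aub78}, and (1) is the Demailly-P\u aun criterion. When $m=0$ and $\lambda=1$, equation \eqref{eq1} is \eqref{PHYM} for line bundles. When $n\geq2$ and $m\geq1$, the equation is of Monge-Amp\`ere type along the fibres and of Laplace type along the base. In that case $\chi$ need not be semipositive, $\alpha$ need not be nef, and $B$ may contain no curves.

The implication (1)$\Rightarrow$(2) comes from the following formula, in which singular fibres are allowed.

\begin{thm}\label{main2}
Let $\pi:X\to(B,\omega)$ be a surjective holomorphic map of connected compact K\"ahler manifolds and $\alpha$ a relatively K\"ahler class. Then
\begin{equation}\label{minmax}
\sup_{\chi}\ \inf_{X^\circ}H(\chi)=\min_{Y}\mu_\alpha(Y),
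\end{equation}
where $\chi$ runs over the relatively K\"ahler forms in $\alpha$ and $Y$ over the dominant subvarieties. In particular, the minimum is attained.
\end{thm}

\begin{remark}
The homogeneous equation $\chi^{m+1}\wedge\omega^{n-1}=0$ is known as the Wess-Zumino-Witten, Finsler-Einstein or geodesic-Einstein equation \cite{Don99,Kob96,FLW19}. Wu \cite{Wu20} constructed weak solutions of its Dirichlet problem. The slopes \eqref{slope} and the inequality ``$\leq$'' in \eqref{minmax} appear, in the polarized case, in work of Feng, Liu and Wan \cite{FLW19} and of Finski \cite{Fin24b}.

The results closest to Theorem \ref{main2} are Finski's. For a submersion with a relatively ample line bundle $L$, he identified the left side of \eqref{minmax} with the asymptotic minimal slope of the direct images $\pi_*L^k$ \cite[Theorem 1.10]{Fin24b}. Over a projective base he computed that slope by restricting to general curves \cite{Fin24a}. In \cite{Fin24c} he constructed $L^1$-approximate solutions of the homogeneous equation and discussed a link with Hessian quotient equations. These methods pass through Hermitian-Yang-Mills theory on $\pi_*L^k$, so they need a line bundle, and they do not produce exact solutions. The recent numerical criteria for Hessian type equations \cite{CNX26,FLZZ26} are formulated for a K\"ahler reference form, whereas $\pi^*\omega$ is degenerate.
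\end{remark}

We now describe the proofs. The analytic difficulty in Theorem \ref{main} is the second order estimate. The equation controls only the trace of the horizontal Hessian, and the Aubin-Yau inequality survives only along the fibres. Moreover, a smooth horizontal lift of a vector field on $B$ is in general not holomorphic, and this creates third order terms that concavity does not absorb. We avoid these terms by maximizing over \emph{all} horizontal lifts, with a penalty that depends on the solution (Proposition \ref{horizontal}). The maximizing lift can be extended holomorphically, and the Kodaira-Spencer tensor then contributes only lower order errors.

For Theorem \ref{main2}, we observe that a lower bound for $H(\chi)$ follows from an upper bound for $\tr_{\chi+t\omega}\omega$. For large $t$, the hypotheses of G.~Chen's theorem on the $J$-equation \cite{Che21} reduce, uniformly in the subvariety, to a lower bound for the slopes. This gives \eqref{minmax} with an infimum in place of the minimum. To see that the infimum is attained, we prove that if $Y$ is not a minimizer, then its subvarieties of nearly minimal slope are not Zariski dense in $Y$ (Proposition \ref{gap}). This is a weak transcendental analogue of Zhang's inequality of successive minima \cite{Zha95}.

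For a vector bundle $E$, let $\PP(E)$ be the bundle of one-dimensional quotients. Metrics $h$ on $\cO(1)$ whose curvature form $\chi_h$ is positive on the fibres correspond to strongly pseudoconvex Finsler metrics on $E^*$. Theorem \ref{main} yields the following counterpart of \eqref{PHYM}.

\begin{cor}\label{bundle}
Let $E$ be a holomorphic vector bundle of rank $r$ over a compact K\"ahler manifold $(B,\omega)$. Let $P$ be the product of a smooth metric on $\cO(1)$ and a volume form on $\PP(E)$. There is a smooth metric $h$ on $\cO(1)$, with $\chi_h$ positive on the fibres, such that
$$h\cdot\chi_h^r\wedge\omega^{n-1}=P$$
if and only if $\mu_{\min}(E)>0$. This metric is unique.
\end{cor}

For $r>1$, the left side is the Finsler version of the Hermitian-Yang-Mills tensor multiplied by the volume form of the fibres, and $h$ is in general not induced by a Hermitian metric. In another direction, we obtain a canonical metric on families of canonically polarized manifolds.

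\begin{cor}\label{canonical}
Let $\pi:X\to(B,\omega)$ be a K\"ahler fibration with $m\geq1$ whose fibres have ample canonical bundle. There is a smooth metric $h$ on $K_{X/B}$, with $\chi_h$ positive on the fibres, such that
$$\chi_h^{m+1}\wedge\omega^{n-1}=h^{-1}\wedge\omega^n$$
if and only if the Kodaira-Spencer map is not identically zero. This metric is unique. Here $h^{-1}$ is viewed as a relative volume form.
\end{cor}

The next corollary was proved in \cite[Theorem 1.3]{Fin24b} for $n=1$. For $n\geq2$, that theorem gives only the direction ``only if''.

\begin{cor}\label{semistable}
Let $L$ be a relatively ample line bundle on a K\"ahler fibration and $\alpha=c_1(L)$. The bundles $E_k=\pi_*L^k$ are asymptotically semistable, that is, $\mu_{\min}(E_k)=\mu(E_k)-o(k)$, if and only if $\mu_\alpha(Y)\geq\mu_\alpha(X)$ for all dominant $Y$.
\end{cor}

Finally, we obtain a Khovanskii-Teissier inequality for classes that need not be nef.

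\begin{thm}\label{main3}
Let $\alpha_1,\alpha_2$ be relatively K\"ahler classes on a K\"ahler fibration that satisfy condition (1) of Theorem \ref{main}. Then
$$\left(\int_X\alpha_1^m\wedge\alpha_2\wedge\omega^{n-1}\right)^{m+1}\geq\left(\int_X\alpha_1^{m+1}\wedge\omega^{n-1}\right)^{m}\int_X\alpha_2^{m+1}\wedge\omega^{n-1}.$$
Equality holds if and only if $\alpha_2=\kappa\alpha_1+\pi^*\rho$ for some $\kappa>0$ and some primitive class $\rho\in H^{1,1}(B,\R)$.
\end{thm}

\section{Background materials}

This section consists of linear algebra at a point $x\in X^\circ$. We identify real $(1,1)$-forms with Hermitian forms. Let $\cV=\ker d\pi$, and write $\Theta_V$ for the restriction of a form $\Theta$ to $\cV$. A \emph{lift} is a complex linear map $\sigma:T_{\pi(x)}B\to T_xX$ with $d\pi\circ\sigma=\mathrm{Id}$. Lifts form an affine space over $\mathrm{Hom}(\pi^*TB,\cV)$.

If $\chi_V>0$, let $\sigma_\chi$ be the lift whose image is $\chi$-orthogonal to $\cV$, and put $\chi_H=\sigma_\chi^*\chi$. Every lift $\sigma$ satisfies
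\begin{equation}\label{square}
\sigma^*\chi=\chi_H+(\sigma-\sigma_\chi)^*\chi_V.
\end{equation}
Splitting $\chi$ into its vertical and horizontal parts, we find for every real $(1,1)$-form $\Theta$ that
\begin{equation}\label{wedge}
n\,\Theta\wedge\chi^m\wedge\omega^{n-1}=\left(\tr_\omega\sigma_\chi^*\Theta+\tr_\omega\chi_H\cdot\tr_{\chi_V}\Theta_V\right)\chi^m\wedge\omega^n.
\end{equation}
Taking $\Theta=\chi$ and using \eqref{square}, we get
\begin{equation}\label{Hmin}
H(\chi)=\tr_\omega\chi_H=\min_\sigma\tr_\omega\sigma^*\chi.
\end{equation}
We call $\chi$ \emph{admissible} if $\chi_V>0$ and $H(\chi)>0$. Such a form determines a Hermitian metric
$$\widehat\chi=\chi-\pi^*\chi_H+H(\chi)\,\omega,$$
and \eqref{wedge} becomes
\begin{equation}\label{linearization}
(m+1)\,\Theta\wedge\chi^m\wedge\omega^{n-1}=(\tr_{\widehat\chi}\Theta)\,\chi^{m+1}\wedge\omega^{n-1}.
\end{equation}
In particular $\tr_{\widehat\chi}\chi=m+1$. Fix a volume element on $\cV_x$, use it to define determinants, and set
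$$\Phi(\chi)=\left(H(\chi)\det\chi_V\right)^{\frac1{m+1}}.$$
Thus $\Phi(\chi)^{m+1}$ is a fixed positive multiple of $\chi^{m+1}\wedge\omega^{n-1}$.

\begin{lemma}\label{algebra}
\begin{enumerate}
\item The admissible forms constitute an open convex cone, stable under addition of semipositive forms.
\item If $\chi_V>0$ and a subspace $S\subset T_xX$ maps onto $T_{\pi(x)}B$, then $H(\chi|_S)\geq H(\chi)$.
\item If $\chi$ is admissible, then $\chi^m\wedge\omega^{n-1}$ is strictly positive. Moreover $\Theta\wedge\chi^m\wedge\omega^{n-1}\geq0$ whenever $\Theta_V>0$ and $H(\Theta)\geq0$.
\item If $\chi$ is admissible, then
\begin{equation}\label{bellman}
(m+1)\Phi(\chi)=\min_{\sigma,\,G}\left(\det G\cdot\tr_\omega\sigma^*\chi+\tr_G\chi_V\right),
\end{equation}
where $G$ runs over the Hermitian metrics on $\cV_x$. The only minimizer is $(\sigma_\chi,\chi_V/\Phi(\chi))$. Consequently $\Phi$ is superadditive, and it does not decrease when a semipositive form is added.
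\end{enumerate}
\end{lemma}

\begin{proof}
Parts (1) and (2) follow from \eqref{Hmin}, and (3) follows from \eqref{wedge} and \eqref{Hmin}. For (4), first minimize in $\sigma$ by \eqref{square}. Then apply the arithmetic-geometric mean inequality to $\det G\cdot H(\chi)$ and the $m$ eigenvalues of $\chi_V$ with respect to $G$. The product of these $m+1$ numbers is $\Phi(\chi)^{m+1}$.
\end{proof}

For $s\in\R$ we have
\begin{equation}\label{shift}
H(\chi+s\omega)=H(\chi)+ns,\qquad\mu_{\alpha+s\omega}(Y)=\mu_\alpha(Y)+ns.
\end{equation}
Let $Y$ be dominant and $\chi\in\alpha$ relatively K\"ahler. The smooth points of $Y$ at which $\pi|_Y$ is a submersion form a dense Zariski open subset, contained in $X^\circ$. By \eqref{Hdef}, the slope $\mu_\alpha(Y)$ is the average of $H(\chi|_Y)$ over this subset with respect to $\chi^q\wedge\omega^n$. Lemma \ref{algebra}(2) therefore gives
\begin{equation}\label{easy}
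\mu_\alpha(Y)\geq\inf_{X^\circ}H(\chi).
\end{equation}

\section{A comparison theorem and the uniform estimate}\label{sec:C0}

In Sections \ref{sec:C0} and \ref{sec:C2}, $\pi$ is a K\"ahler fibration and $\chi_0$ is a closed admissible form. We write $\chi_\phi=\chi_0+\ddb\phi$. The following result plays the role of \cite[Theorem 1.2]{WYY26}.

\begin{thm}\label{comparison}
Let $\lambda\geq0$. Suppose that $\chi_\phi$ and $\chi_\psi$ are admissible and that
$$e^{-\lambda\psi}\chi_\psi^{m+1}\wedge\omega^{n-1}\leq e^{-\lambda\phi}\chi_\phi^{m+1}\wedge\omega^{n-1}.$$
If $\lambda>0$, then $\phi\leq\psi$. If $\lambda=0$, then $\phi-\psi$ is constant.
\end{thm}

\begin{proof}
At a maximum point of $\phi-\psi$ we have $\chi_\phi\leq\chi_\psi$, so $\Phi(\chi_\phi)\leq\Phi(\chi_\psi)$. This settles the case $\lambda>0$. If $\lambda=0$, then
$$\ddb(\phi-\psi)\wedge\int_0^1\chi_{s\phi+(1-s)\psi}^m\wedge\omega^{n-1}\,ds\geq0.$$
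The operator on the left is elliptic by Lemma \ref{algebra}, and the strong maximum principle applies.
\end{proof}

From now until the end of Section \ref{sec:C2}, $\chi=\chi_\phi$ is a smooth admissible solution of
\begin{equation}\label{PDE}
\chi^{m+1}\wedge\omega^{n-1}=e^{\lambda\phi+F}\chi_0^{m+1}\wedge\omega^{n-1},\qquad\lambda\geq0.
\end{equation}
If $\lambda=0$, we normalize $\phi$ to have mean zero with respect to $\chi_0^m\wedge\omega^n$. Constants are allowed to depend on $\pi,\omega,\chi_0,\lambda$ and an upper bound for $\|F\|_{C^2}$.

\begin{prop}\label{C0}
We have $\sup_X|\phi|\leq C$.
\end{prop}

\begin{proof}
For $\lambda>0$, compare $\phi$ with the constants $\pm\lambda^{-1}\sup|F|$.

For $\lambda=0$ we follow Yau's iteration. Put $\chi_s=(1-s)\chi_0+s\chi$ and $\Theta=\sq\,\p\phi\wedge\bp\phi$. For $0<s<1$ and $\tau>0$, superadditivity gives $\Phi(\chi_s+\tau\Theta)\geq\Phi((1-s)\chi_0+\tau\Theta)$. Since $\Theta^2=0$, the $(m+1)$-st powers of both sides are affine in $\tau$. Comparing the coefficients of $\tau$ gives
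$$\Theta\wedge\chi_s^m\wedge\omega^{n-1}\geq(1-s)^m\,\Theta\wedge\chi_0^m\wedge\omega^{n-1}.$$
Hence, for $p\geq2$,
\begin{align*}
\int_X\phi|\phi|^{p-2}\left(\chi_0^{m+1}-\chi^{m+1}\right)\wedge\omega^{n-1}
&=(m+1)(p-1)\int_0^1\!\!\int_X|\phi|^{p-2}\,\Theta\wedge\chi_s^m\wedge\omega^{n-1}\,ds\\
&\geq(p-1)\int_X|\phi|^{p-2}\,\Theta\wedge\chi_0^m\wedge\omega^{n-1}.
\end{align*}
As $\chi_0^m\wedge\omega^{n-1}$ is strictly positive, this yields $\int_X|\nabla|\phi|^{p/2}|^2\leq Cp\int_X|\phi|^{p-1}$ in a fixed metric. The case $p=2$ and the Poincar\'e inequality bound $\|\phi\|_{L^2}$. Moser iteration then bounds $\sup|\phi|$.
\end{proof}

\section{A priori estimates}\label{sec:C2}

\begin{thm}\label{estimate}
There are $\vartheta\in(0,1)$ and $C$ such that $C^{-1}\widehat\chi_0\leq\widehat\chi\leq C\widehat\chi_0$ and $\|\phi\|_{C^{2,\vartheta}}\leq C$.
\end{thm}

We fix the following notation:
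$$\sigma_0=\sigma_{\chi_0},\quad\beta=\chi_0-\pi^*\chi_{0,H}+\omega,\quad H=H(\chi),\quad Lf=\tr_{\widehat\chi}\ddb f,\quad\cT=\tr_{\widehat\chi}\beta.$$
Thus $\beta$ is a fixed Hermitian metric on $X$. Norms without a subscript are taken with respect to $\beta$ and $\omega$. By \eqref{square} applied to $\beta$,
\begin{equation}\label{T}
\cT=\tr_{\chi_V}\beta_V+\frac{n+|\sigma_\chi-\sigma_0|^2}{H}.
\end{equation}
Choose $\delta\in(0,1)$ such that $\chi_0-\delta\beta$ is admissible. Its trace with respect to $\widehat\chi$ is positive by Lemma \ref{algebra}(3), so
\begin{equation}\label{Lphi}
L\phi\leq m+1-\delta\cT.
\end{equation}
By \eqref{PDE} and Proposition \ref{C0},
\begin{equation}\label{det}
C^{-1}\leq H\cdot\frac{\det\chi_V}{\det\beta_V}\leq C.
\end{equation}

We use holomorphic coordinates $(z^i,y^a)$ in which $\pi(z,y)=z$, and write $\omega=\sq\,g_{i\bar j}dz^i\wedge d\bar z^j$. If $u$ is a local potential of $\chi$, then \eqref{PDE} reads
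\begin{equation}\label{local}
\log\left(g^{i\bar j}S_{i\bar j}\right)+\log\det(u_{a\bar b})=\widetilde F,\qquad S_{i\bar j}=u_{i\bar j}-u_{i\bar b}u^{a\bar b}u_{a\bar j}.
\end{equation}
Here $(S_{i\bar j})$ is the matrix of $\chi_H$, and $\widetilde F=\lambda\phi+F+\log\left(H(\chi_0)\det\chi_{0,V}\right)$. A change of such coordinates alters $\widetilde F$ by a pluriharmonic function, and
\begin{equation}\label{RHS}
\ddb\widetilde F\geq\lambda\chi-C\beta.
\end{equation}

\begin{lemma}\label{differentiate}
Let $x_0\in X$ and let $z$ be normal coordinates for $\omega$ at $\pi(x_0)$. Let $\xi$ be a holomorphic vector field near $x_0$ with $\xi(x_0)\neq0$. The following hold at $x_0$.
\begin{enumerate}
\item If $d\pi(\xi)\equiv0$, then $L\log\chi(\xi,\xi)\geq-C|\xi|^2/\chi(\xi,\xi)$.
\item If $d\pi(\xi)\equiv\p/\p z^j$, then
$$L\left(\chi(\xi,\xi)\right)\geq\lambda\chi(\xi,\xi)-C|\xi|^2-H^{-1}\left(\p_j\p_{\bar j}g^{k\bar l}\right)S_{k\bar l},$$
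with no summation over $j$.
\end{enumerate}
\end{lemma}

\begin{proof}
In both cases the flow of $\xi$ provides fibre coordinates $y$ in which $\xi$ has constant coefficients, with $z$ unchanged. After replacing $y$ by a linear combination of $y$ and $z$, we may assume that $u_{a\bar b}=\delta_{ab}$ and $u_{i\bar a}=0$ at $x_0$. At that point $L=\sum_a\p_a\p_{\bar a}+H^{-1}\sum_i\p_i\p_{\bar i}$, and
$$\xi\bar\xi\,S_{i\bar i}=u_{i\bar i\xi\bar\xi}-\sum_a\left(|u_{i\bar a\xi}|^2+|u_{a\bar i\xi}|^2\right).$$
Apply $\xi\bar\xi$ to \eqref{local}. The first derivatives of $g$ vanish at $\pi(x_0)$, so
\begin{equation}\label{twice}
\begin{split}
L(u_{\xi\bar\xi})={}&\widetilde F_{\xi\bar\xi}-H^{-1}(g^{k\bar l})_{\xi\bar\xi}S_{k\bar l}+\frac{|H_\xi|^2}{H^2}\\
&+\sum_{a,b}|u_{a\bar b\xi}|^2+H^{-1}\sum_{i,a}\left(|u_{i\bar a\xi}|^2+|u_{a\bar i\xi}|^2\right).
\end{split}
\end{equation}
Together with \eqref{RHS}, this proves (2). In case (1), the derivatives of $g$ along $\xi$ vanish and $u_{\xi\bar\xi}=\sum_a|\xi^a|^2$ at $x_0$. By the Cauchy-Schwarz inequality,
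\begin{align*}
|\p u_{\xi\bar\xi}|^2_{\widehat\chi}&=\sum_a|u_{a\bar\xi\xi}|^2+H^{-1}\sum_i|u_{i\bar\xi\xi}|^2\\
&\leq u_{\xi\bar\xi}\Big(\sum_{a,b}|u_{a\bar b\xi}|^2+H^{-1}\sum_{i,a}|u_{i\bar a\xi}|^2\Big).
\end{align*}
Hence $L\log u_{\xi\bar\xi}\geq\widetilde F_{\xi\bar\xi}/u_{\xi\bar\xi}$, and (1) follows from \eqref{RHS}.
\end{proof}

\begin{prop}\label{vertical}
There is $C_1$ such that $\chi_V\leq C_1\beta_V$.
\end{prop}

\begin{proof}
We may assume $m\geq1$. Let $(x_0,\xi)$ maximize $\log\chi(\xi,\xi)-A\phi$ on the unit sphere bundle of $(\cV,\beta_V)$. It suffices to bound $\chi(\xi,\xi)$ at this point, so we assume $\chi(\xi,\xi)\geq1$. Extend $\xi$ to a holomorphic section of $\cV$ whose Chern derivative vanishes at $x_0$. Then $L\log|\xi|^2\leq C\cT$ at $x_0$, and $\log\chi(\xi,\xi)-\log|\xi|^2-A\phi$ has a local maximum there. Lemma \ref{differentiate}(1) and \eqref{Lphi} give
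$$0\geq-C-C\cT+A\delta\cT-A(m+1).$$
Taking $A=(C+1)/\delta$, we obtain a bound for $\cT(x_0)$. By \eqref{T}, the function $H$ and all eigenvalues of $\chi_V$ have positive lower bounds at $x_0$. By \eqref{det}, these eigenvalues are then bounded above at $x_0$.
\end{proof}

The next proposition is the central estimate.

\begin{prop}\label{horizontal}
We have $\tr_\omega\sigma_0^*\chi\leq C$.
\end{prop}

\begin{proof}
On the affine bundle of all lifts, consider the function
$$Q(x,\sigma)=\tr_\omega\sigma^*\chi-w\,|\sigma-\sigma_0|^2+De^{-\phi},\qquad w=Ke^{A\phi}.$$
The constants $A$, $K$, $D$ are chosen in this order. Once $A$ is fixed, we take $K$ such that $w\geq\max(1,2C_1)$ on $X$. By Proposition \ref{vertical}, the quadratic part of $Q$ in $\sigma$ is negative definite, so $Q$ attains its maximum at some $(x_0,\sigma)$. We claim that, for suitable $A$ and $D$,
\begin{equation}\label{claim}
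\cT(x_0)\leq2(m+1)/\delta.
\end{equation}
Suppose not. Then $\cT\geq1$ and $L\phi\leq-\delta\cT/2$ at $x_0$. In the following computation, $C$ is independent of $A$, $K$ and $D$.

Give the holomorphic bundle $\mathrm{Hom}(\pi^*TB,\cV)$ the metric $w|\cdot|^2$, and let $\nabla$ be its Chern connection. Extend $\sigma$ to a holomorphic lift near $x_0$, and put $\eta=\sigma-\sigma_0$. We may add to the extension any holomorphic section of this bundle that vanishes at $x_0$. We can therefore arrange that
$$\nabla^{1,0}\eta=0\quad\text{at }x_0.$$
The function $x\mapsto Q(x,\sigma(x))$ has a local maximum at $x_0$. We apply $L$ to each of its three terms at that point.

\smallskip\noindent\emph{The first term.} Take normal coordinates $z$ at $\pi(x_0)$ and put $\xi_j=\sigma(\p/\p z^j)$, so that $\tr_\omega\sigma^*\chi=g^{k\bar l}\chi(\xi_k,\xi_l)$. Let $R^{k\bar l}=\sum_j\p_j\p_{\bar j}g^{k\bar l}$, which is the Ricci tensor of $\omega$ at $\pi(x_0)$. Summing Lemma \ref{differentiate}(2) over $j$ and using $\lambda\tr_\omega\sigma^*\chi\geq0$, we obtain
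$$L(\tr_\omega\sigma^*\chi)\geq-C(1+|\eta|^2)+H^{-1}R^{k\bar l}\left(\chi(\xi_k,\xi_l)-S_{k\bar l}\right).$$
By \eqref{square}, the matrix in the last bracket is that of $(\sigma-\sigma_\chi)^*\chi_V$. In particular, the trace-free part of $\chi_H$ has cancelled. By Proposition \ref{vertical}, this matrix has norm at most $C(|\eta|^2+|\sigma_\chi-\sigma_0|^2)$. It follows from \eqref{T} that
\begin{equation}\label{first}
L(\tr_\omega\sigma^*\chi)\geq-C(1+|\eta|^2)\cT.
\end{equation}

\noindent\emph{The second term.} Let $\mathcal R=\tr_{\widehat\chi}(\sq\,\nabla^2)$ be the mean curvature of $\nabla$. Since $\nabla^{1,0}\eta=0$ at $x_0$, the Bochner formula gives
$$w^{-1}L(w|\eta|^2)=|\bp\eta|^2_{\widehat\chi}-\langle\mathcal R\eta,\eta\rangle+2\operatorname{Re}\left\langle\tr_{\widehat\chi}\left(\sq\,\nabla^{1,0}\bp\eta\right),\eta\right\rangle.$$
As $\sigma$ is holomorphic, $\bp\eta=-\bp\sigma_0$ is a fixed smooth tensor on $X$. Moreover $\nabla=\nabla_0+A\,\p\phi$, where $\nabla_0$ is the Chern connection of the fixed metric $|\cdot|^2$. Therefore
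$$|\bp\eta|^2_{\widehat\chi}\leq C\cT,\qquad-\langle\mathcal R\eta,\eta\rangle\leq(C\cT+A\,L\phi)|\eta|^2,$$
and the last term of the Bochner formula is at most
$$C|\eta|\left(\cT+A|\p\phi|_{\widehat\chi}\cT^{1/2}\right)\leq C'(1+|\eta|^2)\cT+A^2|\p\phi|^2_{\widehat\chi}.$$
After enlarging $C$, we have both \eqref{first} and
\begin{equation}\label{second}
L(w|\eta|^2)\leq w\left((C-A\delta/2)|\eta|^2\cT+C\cT+A^2|\p\phi|^2_{\widehat\chi}\right).
\end{equation}

\noindent\emph{The third term.} We have $L(e^{-\phi})\geq e^{-\phi}\big(\delta\cT/2+|\p\phi|^2_{\widehat\chi}\big)$.

\smallskip
Choose $A=4C/\delta$. Since $w\geq1$, the total coefficient of $|\eta|^2\cT$ in $LQ$ is nonnegative. Hence
$$0\geq LQ\geq\left(\tfrac12\delta De^{-\phi}-C-Cw\right)\cT+\left(De^{-\phi}-A^2w\right)|\p\phi|^2_{\widehat\chi}.$$
By Proposition \ref{C0}, the right side is positive for a uniform large $D$. This contradiction proves \eqref{claim}.

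At $x_0$, \eqref{claim} and \eqref{T} bound $\chi_V$ from below. Then \eqref{det} bounds $H$ from above, and \eqref{T} bounds $|\sigma_\chi-\sigma_0|$. By \eqref{square},
$$\tr_\omega\sigma^*\chi\leq H+2C_1|\sigma_\chi-\sigma_0|^2+2C_1|\eta|^2\leq C+w|\eta|^2\quad\text{at }x_0.$$
So the maximum of $Q$ is uniformly bounded. Evaluating $Q$ at $(x,\sigma_0(x))$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{estimate}]
Propositions \ref{vertical} and \ref{horizontal} bound $\chi_V$ and $H$ from above, and then \eqref{det} bounds both from below. By \eqref{square} and Proposition \ref{horizontal}, $|\sigma_\chi-\sigma_0|\leq C$. Hence $\widehat\chi$ is uniformly equivalent to $\widehat\chi_0$. Also $0<\tr_\beta\chi\leq C$, so the $W^{2,p}$-estimates for the Laplacian bound $\phi$ in $C^{1,1/2}$.

Work in one of finitely many fixed charts. The minimizers in \eqref{bellman} stay in a fixed compact set $\mathcal P$ of pairs of constant matrices $(\sigma,G)$ with $G>0$. Thus the local potential $u$ solves
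$$\min_{(\sigma,G)\in\mathcal P}\left(\det G\cdot\tr_\omega\sigma^*(\ddb u)+\tr_G(\ddb u)_V\right)=(m+1)e^{\widetilde F/(m+1)}.$$
This is a uniformly elliptic concave equation. Its coefficients are uniformly Lipschitz in the base point, and its right side is bounded in $C^{1/2}$. The $C^{2,\vartheta}$-estimate follows from the Evans-Krylov theorem in Caffarelli's form \cite[Theorems 6.6 and 8.1]{CC95}.
\end{proof}

\section{The min-max formula}

In this section we prove Theorem \ref{main2}, so $\pi$ need not be a submersion. By \eqref{shift}, we may assume that $\alpha$ is K\"ahler. Then $\alpha-s\omega$ is also K\"ahler for small $s>0$, and so
$$\gamma:=\inf_{Y\text{ dominant}}\mu_\alpha(Y)>0.$$
For $a,t>0$ put
$$c(a,t)=\frac{n^2}{nt+a}.$$
Let $\Theta$ be a positive form on a vector space that maps onto a tangent space of $B$, and let $\lambda_1,\dots,\lambda_n$ be the eigenvalues of $\Theta_H$ with respect to $\omega$. Then $\tr_\Theta\omega=\sum\lambda_i^{-1}\geq n^2/H(\Theta)$. Consequently,
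\begin{equation}\label{harmonic}
\tr_\Theta\omega\leq c(a,t)\quad\Longrightarrow\quad H(\Theta-t\omega)\geq a,
\end{equation}
and the same holds with both inequalities strict.

We use the following theorem of G.~Chen \cite[Theorem 1.11 in the arXiv version]{Che21}, in the case of a positive density.

\begin{thm}[Chen]\label{chen}
Let $(M,\theta)$ be a compact K\"ahler manifold of dimension $d$, $A$ a K\"ahler class, and $c,\eps>0$. Suppose that
$$\int_W\left((c-\eps)A^p-p\,\theta\wedge A^{p-1}\right)\geq0$$
for every irreducible subvariety $W\subseteq M$ of dimension $p\geq1$. Then, for every volume form $\nu$ of total mass $\int_M(cA^d-d\,\theta\wedge A^{d-1})$, there is a K\"ahler form $\Om\in A$ with $(c-\tr_\Om\theta)\,\Om^d=\nu$.
\end{thm}

The hypothesis holds for some $\eps$ whenever $A$ contains a K\"ahler form $\Om'$ with $\tr_{\Om'}\theta<c$.

\subsection{The adiabatic limit}

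\begin{prop}\label{adiabatic}
Let $0<a<\gamma$. For all sufficiently large $t$, the class $A=\alpha+t\omega$ contains a K\"ahler form $\Om$ with $\tr_\Om\omega<c(a,t)$ on $X$.
\end{prop}

\begin{proof}
Write $c=c(a,t)$ and $ct=n-\varrho$, where $\varrho=na/(nt+a)<a/t$. For an irreducible subvariety $W$ of dimension $p\geq1$ and $0\leq k\leq n$, set
$$b_k=\binom pk t^k\int_W\alpha^{p-k}\wedge\omega^k\geq0,$$
with $b_k=0$ if $k>p$. Then $\int_WA^p=\sum b_k$, and
\begin{equation}\label{J}
J(W):=\int_W\left(cA^p-p\,\omega\wedge A^{p-1}\right)=\frac1t\sum_{k=0}^n(n-k-\varrho)\,b_k.
\end{equation}
If $W$ is not dominant, then $b_n=0$. If $W$ is dominant, then
\begin{equation}\label{ratio}
b_{n-1}=\frac{\mu_\alpha(W)}t\,b_n.
\end{equation}
In both cases $b_n\leq tS/\gamma$, where $S=\sum_{k<n}b_k$. It follows that
$$tJ(W)\geq(1-\varrho)S-\varrho b_n\geq\Big(1-\frac at-\frac a\gamma\Big)S,\qquad\int_WA^p\leq\Big(1+\frac t\gamma\Big)S.$$
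Hence, for each large $t$, there is $\eps>0$ independent of $W$ such that
$$J(W)\geq(m+n+1)\,\eps\int_WA^p.$$
Let $\Om_1\in A$ be any K\"ahler form, and put $\theta=\omega+\eps\Om_1$. Since $p\leq m+n$, the hypothesis of Theorem \ref{chen} holds on $X$. We obtain a K\"ahler form $\Om\in A$ with $\tr_\Om\omega\leq\tr_\Om\theta<c$.
\end{proof}

By \eqref{harmonic}, the relatively K\"ahler form $\Om-t\omega\in\alpha$ has $H>a$ on $X^\circ$. Together with \eqref{easy}, this shows that the left side of \eqref{minmax} equals $\gamma$. It remains to prove that $\gamma$ is attained.

\subsection{A Morse type inequality}

For a K\"ahler form $\theta$ and $c>0$, let $\cK(\theta,c)$ be the set of positive $(1,1)$-forms $\Theta$ at a point with $\tr_\Theta\theta\leq c$. It is closed, convex, and stable under addition of semipositive forms.

In the next two lemmas, $M$ is a connected compact manifold of dimension $d$ with K\"ahler forms $\theta$, $\beta$ and $\Om'$, where $\tr_{\Om'}\theta<c$. We put $A=[\Om']$ and
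\begin{equation}\label{vw}
\begin{split}
\mathsf v&=\int_M\left(cA^d-d\,\theta\wedge A^{d-1}\right),\\
\mathsf w&=d\int_M\beta\wedge\left(cA^{d-1}-(d-1)\,\theta\wedge A^{d-2}\right).
\end{split}
\end{equation}
We fix $\delta>0$ with $2\delta\,\mathsf w<\mathsf v$. The first lemma adapts the duality argument of Lamari, Chiose and Popovici \cite{Lam99,Chi16,Pop16}.

\begin{lemma}\label{morse}
There is a closed positive current $T=\Om'-\delta\beta+\ddb u$ that is a weak limit of smooth forms with values in $\cK(\theta,c)$.
\end{lemma}

\begin{proof}
Let $\mathcal C$ be the convex set of smooth, not necessarily closed, forms with values in $\cK(\theta,c)$. We claim that $\Om'-\delta\beta$ lies in the weak closure of $\mathcal C+\ddb\,C^\infty(M,\R)$. Otherwise, the Hahn-Banach theorem gives a smooth real $(d-1,d-1)$-form $G$ with $\p\bp G=0$ and
\begin{equation}\label{separate}
\int_M(\Om'-\delta\beta)\wedge G<\inf_{\Theta\in\mathcal C}\int_M\Theta\wedge G.
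\end{equation}
Since $\mathcal C$ is stable under addition of semipositive forms, $G\geq0$. After adding a small multiple of $\beta^{d-1}$ and rescaling, we may assume that $G>0$ and $\int_M\beta\wedge G=\mathsf v$. By Theorem \ref{chen} there is a K\"ahler form $\Om\in A$ with
$$s\,\Om^d=\nu:=\beta\wedge G,\qquad s:=c-\tr_\Om\theta>0.$$
Define a smooth positive function $e$ by
$$\frac se=2\left(s\tr_\Om\beta+\langle\beta,\theta\rangle_\Om\right).$$
At a point, take a frame in which $\Om$ is the identity and $\beta=\operatorname{diag}(\beta_i)$. Then $e\beta_i\leq1/2$, and
$$\tr_{\Om-e\beta}\theta=\sum_i\frac{\theta_{i\bar i}}{1-e\beta_i}\leq\tr_\Om\theta+2e\langle\beta,\theta\rangle_\Om\leq c.$$
So $\Om-e\beta\in\mathcal C$, and \eqref{separate} gives $\int_Me\,\nu<\delta\,\mathsf v$. On the other hand,
$$d(d-1)\,\beta\wedge\theta\wedge\Om^{d-2}=\left(\tr_\Om\beta\cdot\tr_\Om\theta-\langle\beta,\theta\rangle_\Om\right)\Om^d,$$
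which shows that $\int_Me^{-1}\nu=2\mathsf w$. By the Cauchy-Schwarz inequality,
$$\mathsf v^2\leq\int_Me\,\nu\cdot\int_Me^{-1}\nu<2\delta\,\mathsf v\,\mathsf w,$$
contrary to the choice of $\delta$. The claim is proved.

Take a net $\Theta_k+\ddb u_k\to\Om'-\delta\beta$ with $\Theta_k\in\mathcal C$. The masses $\int_M\Theta_k\wedge\beta^{d-1}$ converge, so a subnet of $\Theta_k$ converges to a positive current $T$. The difference $T-\Om'+\delta\beta$ is a limit of exact forms, hence is exact. We conclude by the $\p\bp$-lemma.
\end{proof}

The second lemma uses the gluing method of B\l ocki and Ko\l odziej \cite{BK07}, as in \cite[Section 4]{Che21}.

\begin{lemma}\label{glue}
Let $c'>c$. There are a proper analytic subset $Z\subset M$ and, for small $r>0$, smooth forms $\Theta_r\in A$ with values in $\cK(\theta,c')$, with the following property. For each $x\notin Z$, the form $\Theta_r-\frac\delta2\beta$ lies in $\cK(\theta,c')$ at $x$ when $r$ is small enough.
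\end{lemma}

\begin{proof}
Let $T$ and $u$ be given by Lemma \ref{morse}, with $u$ quasi-plurisubharmonic. Choose finitely many small coordinate balls $U_j''\Subset U_j'\Subset U_j$ such that the $U_j''$ cover $M$. On $U_j$, choose a K\"ahler form $\theta_j$ with constant coefficients and a smooth bounded function $\psi_j$ such that
$$\theta_j\leq\theta\leq\frac{c'}c\,\theta_j,\qquad\ddb\psi_j=\Om'-\delta\beta,\qquad u_j:=u+\psi_j\leq0.$$
Then $\ddb u_j=T$ and $\cK(\theta,c)\subset\cK(\theta_j,c)\subset\cK(\theta,c')$. Let $u_{j,r}$ be the convolution of $u_j$ with a standard radial kernel supported in the ball of radius $r$. As $\cK(\theta_j,c)$ is a fixed closed convex set, it contains the values of $\ddb u_{j,r}$ near $\overline{U_j'}$.

Choose smooth functions $\kappa_j$ equal to $0$ on $U_j''$ and to $-1$ near $\p U_j'$. Fix $\eta\in(0,1)$ with $\eta\,\ddb\kappa_j\geq-\frac\delta2\beta$ on $\overline{U_j'}$ for all $j$. The functions $\phi_{j,r}=u_{j,r}-\psi_j+\eta\kappa_j$ satisfy
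\begin{equation}\label{localgood}
\Om'+\ddb\phi_{j,r}-\tfrac\delta2\beta\in\cK(\theta,c')\quad\text{on }U_j'.
\end{equation}

We claim that there is $\tau>0$ such that, for all small $r$ and all $x\in\p U_j'\cap U_k''$,
\begin{equation}\label{dominate}
\phi_{j,r}(x)\geq\tau\log r-1\quad\Longrightarrow\quad\phi_{k,r}(x)\geq\phi_{j,r}(x)+\eta/2.
\end{equation}
All error terms below are uniform in $x$. Let $N(s)$ be the maximum of $u_k$ on the closed ball of centre $x$ and radius $s$ in the $k$-th chart. It is nonpositive, increasing and convex in $\log s$, for $s$ up to a fixed radius $r_0$. Choose $\Lambda\geq3$ such that the ball of radius $r$ about $x$ in the $j$-th chart lies in the ball of radius $\Lambda r$ in the $k$-th chart. Since $u_k-\psi_k=u_j-\psi_j$,
\begin{equation}\label{N}
N(\Lambda r)-\psi_k(x)\geq\phi_{j,r}(x)+\eta-o(1).
\end{equation}
Under the hypothesis of \eqref{dominate}, this gives $N(\Lambda r)\geq\tau\log r-C$. By convexity,
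$$N(\Lambda r)-N(r)\leq\log\Lambda\cdot\frac{N(r_0)-N(\Lambda r)}{\log(r_0/\Lambda r)}\leq(\tau+o(1))\log\Lambda.$$
Let $y$ be a point at which $N(r)$ is attained. We have $B(x,r)\subset B(y,2r)\subset B(x,3r)$. The mean value inequality on $B(y,2r)$, applied to the nonnegative superharmonic function $N(3r)-u_k$, gives
$$N(3r)-u_{k,r}(x)\leq C_0\left(N(3r)-N(r)\right),$$
where $C_0$ depends only on the kernel. Hence
$$u_{k,r}(x)\geq N(\Lambda r)-(C_0+1)(\tau+o(1))\log\Lambda.$$
Together with \eqref{N}, this proves \eqref{dominate}, provided that $(C_0+1)\tau\log\Lambda<\eta/4$.

Define $\phi_r(x)$ as the regularized maximum \cite[I.5.18]{Dem12}, with width $\eta/5$, of the constant $\tau\log r$ and of the numbers $\phi_{j,r}(x)$ with $x\in U_j'$. By \eqref{dominate}, the function $\phi_{j,r}$ does not contribute near $\p U_j'$, so $\phi_r$ is smooth. At each point, $\Theta_r=\Om'+\ddb\phi_r$ dominates a convex combination of $\Om'$ and of the forms $\Om'+\ddb\phi_{j,r}$. Thus $\Theta_r$ takes values in $\cK(\theta,c')$.

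Let $Z$ be the set where the Lelong number of $u$ is at least $\tau/2$. It is a proper analytic subset by Siu's theorem \cite{Siu74}. If $x\in U_k''\setminus Z$, then $\phi_{k,r}(x)/\log r$ tends to the Lelong number at $x$, so $\phi_{k,r}(x)-\tau\log r\to+\infty$. For small $r$ the constant therefore does not contribute near $x$, and the last assertion follows from \eqref{localgood}.
\end{proof}

\subsection{The least slope is attained}

\begin{prop}\label{gap}
Let $Y$ be a dominant subvariety with $\mu_\alpha(Y)>\gamma$. There are $\delta'>0$ and an analytic subset $Z_Y\subsetneq Y$ such that $\mu_\alpha(W)\geq\gamma+\delta'$ for every dominant $W\subseteq Y$ not contained in $Z_Y$.
\end{prop}

\begin{proof}
Let $f:M\to Y$ be a resolution of singularities by a compact K\"ahler manifold of dimension $d=q+n$. We omit $f^*$ from the notation, and fix a K\"ahler form $\beta\geq\omega$ on $M$.

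First evaluate the numbers \eqref{vw} for $A=\alpha+t\omega$, $\theta=\omega$ and $c=c(a,t)$, where $0<a<\gamma$. By \eqref{J}, \eqref{ratio} and $\varrho=a/t+O(t^{-2})$,
$$\mathsf v=t^{n-2}\binom dn\left(\mu_\alpha(Y)-a\right)\int_M\alpha^q\wedge\omega^n+O(t^{n-3}).$$
In the analogous expansion of $\mathsf w$, the term with $k=n$ is nonpositive. Hence
$$\mathsf w\leq t^{n-2}\,d\binom{d-1}{n-1}\int_M\beta\wedge\alpha^q\wedge\omega^{n-1}+O(t^{n-3}).$$
Since $\mu_\alpha(Y)-a>\mu_\alpha(Y)-\gamma>0$, there is $\delta>0$, \emph{independent of $a$}, such that $2\delta\,\mathsf w<\mathsf v$ for all $t\geq t(a)$.

Put $\delta'=n\delta/(8(m+1))$, and fix $a\in(0,\gamma)$ with $\gamma-a<\delta'$. Fix $t\geq t(a)$ so large that Proposition \ref{adiabatic} provides a K\"ahler form $\Om\in\alpha+t\omega$ on $X$ with $\tr_\Om\omega<c':=c(a,t)$. Choose $c<c'$ so close to $c'$ that $\tr_\Om\omega<c$ and $2\delta\,\mathsf w<\mathsf v$ still hold. On $M$, set
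$$\Om'=\Om+\eps\beta,\qquad\theta=\omega+\eps^2\beta.$$
The trace of a semipositive form does not increase under restriction to a subspace, and $f$ is generically an immersion. Hence $\tr_{\Om'}\theta\leq\max_X\tr_\Om\omega+d\eps$ on $M$. For small $\eps\in(0,\delta/4)$, the data $\Om',\theta,\beta,c,\delta$ therefore satisfy the assumptions of Lemma \ref{glue}. Let $Z$ and $\Theta_r$ be given by that lemma. Let $Z_Y$ be the union of $f(Z)$ and the locus over which $f$ is not an isomorphism.

Let $W\not\subset Z_Y$ be dominant of dimension $p+n$, and let $W'\subset M$ be its strict transform. Put
$$\alpha'=\alpha-\tfrac an\omega,\qquad\chi=\Om-\left(t+\tfrac an\right)\omega\in\alpha',\qquad\Theta_r'=\Theta_r-\left(t+\tfrac an\right)\omega\in\alpha'+\eps\beta.$$
Consider the dense Zariski open subset of $W'\setminus Z$ on which $W'$ is smooth, $f$ is a local isomorphism and $\pi\circ f|_{W'}$ is a submersion. On this set, \eqref{harmonic} shows that $\chi|_{W'}$ is admissible and that $H(\Theta_r'|_{W'})\geq0$. At each of its points we also have $H\big((\Theta_r'-\frac\delta2\beta)|_{W'}\big)\geq0$ for small $r$. Both of these forms are positive on the fibres. Lemma \ref{algebra}(3), applied to $W'$, gives
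$$\Theta_r'\wedge\chi^p\wedge\omega^{n-1}\geq0,\qquad\liminf_{r\to0}\,\Theta_r'\wedge\chi^p\wedge\omega^{n-1}\geq\tfrac\delta2\,\beta\wedge\chi^p\wedge\omega^{n-1}.$$
The integrals of $\Theta_r'\wedge\chi^p\wedge\omega^{n-1}$ over $W'$ are cohomological. By Fatou's lemma and $\beta\geq\omega$,
$$\int_W(\alpha')^{p+1}\wedge\omega^{n-1}\geq\Big(\frac\delta2-\eps\Big)\int_{W'}\beta\wedge\chi^p\wedge\omega^{n-1}\geq\frac\delta4\int_W(\alpha')^p\wedge\omega^n.$$
Thus $\mu_\alpha(W)-a=\mu_{\alpha'}(W)\geq2\delta'$, and so $\mu_\alpha(W)\geq\gamma+\delta'$.
\end{proof}

\section{Proofs of main results}

\begin{proof}[Proof of Theorem \ref{main2}]
We keep the normalization of the previous section, where the left side of \eqref{minmax} was shown to equal $\gamma$. Consider the dominant subvarieties $Y$ that contain dominant subvarieties of slope arbitrarily close to $\gamma$. The manifold $X$ is one of them. Choose such a $Y$ of minimal dimension.

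Suppose that $\mu_\alpha(Y)>\gamma$. By Proposition \ref{gap}, a minimizing sequence in $Y$ eventually lies in $Z_Y$. A subsequence then lies in a single irreducible component of $Z_Y$. This component is dominant and has smaller dimension than $Y$, a contradiction. Hence $\mu_\alpha(Y)=\gamma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The equivalence of (1) and (2) is Theorem \ref{main2}. A relatively K\"ahler solution of \eqref{eq0} or \eqref{eq1} is admissible by \eqref{Hdef}, so each of (3) and (4) implies (2).

Assume (2). A change of $\chi_0$ within its class only changes $\nu$ in \eqref{eq1}, so we may take $\chi_0$ admissible. Write $\nu=e^F\chi_0^{m+1}\wedge\omega^{n-1}$. For $\lambda\geq0$ and $s\in[0,1]$, consider
\begin{equation}\label{path}
\chi_\phi^{m+1}\wedge\omega^{n-1}=e^{\lambda\phi+sF+c_s}\chi_0^{m+1}\wedge\omega^{n-1}.
\end{equation}
Here $c_s=0$ if $\lambda>0$. If $\lambda=0$, then $c_s$ is the constant for which both sides have the same integral, and $|c_s|\leq\sup|F|$. Let $I$ be the set of $s$ for which \eqref{path} has a smooth admissible solution. It contains $0$.

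By \eqref{linearization}, the linearized operator at a solution is $L-\lambda$. It is invertible on H\"older spaces if $\lambda>0$. The form $\chi_\phi^m\wedge\omega^{n-1}$ is closed and strictly positive, so $L$ is self-adjoint with respect to $\chi_\phi^{m+1}\wedge\omega^{n-1}$ and its kernel consists of the constants. In either case, the implicit function theorem shows that $I$ is open.

Theorem \ref{estimate} and the Schauder estimates bound the solutions in every $C^k$ and keep them uniformly admissible. So $I$ is closed, and $1\in I$. In (3), the constant $c$ is determined by integration. Uniqueness in (3) and (4) then follows from Theorem \ref{comparison}.
\end{proof}

\section{Intersection number inequalities}

We follow the method that Gromov \cite{Gro90} used to derive the Khovanskii-Teissier inequalities from Yau's theorem.

\begin{proof}[Proof of Theorem \ref{main3}]
Put $V_i=\int_X\alpha_i^{m+1}\wedge\omega^{n-1}>0$ and $\kappa=(V_2/V_1)^{1/(m+1)}$. Fix a volume form $\nu$ of mass one. By Theorem \ref{main}, there are admissible forms $\chi_i\in\alpha_i$ with $\chi_i^{m+1}\wedge\omega^{n-1}=V_i\,\nu$. Then $\Phi(\chi_2)=\kappa\,\Phi(\chi_1)$ everywhere. Apply \eqref{bellman} to $\chi_2$, and test it with the minimizer for $\chi_1$. This gives $\tr_{\widehat\chi_1}\chi_2\geq(m+1)\kappa$. By \eqref{linearization},
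$$\chi_2\wedge\chi_1^m\wedge\omega^{n-1}\geq\kappa V_1\,\nu.$$
Integrating over $X$ proves the inequality.

If equality holds, then $\chi_1$ and $\chi_2$ have the same minimizer at every point. Hence $\sigma_{\chi_1}=\sigma_{\chi_2}$, $\chi_{2,V}=\kappa\chi_{1,V}$ and $H(\chi_2)=\kappa H(\chi_1)$. The closed form $\chi_2-\kappa\chi_1$ is then annihilated by every vertical vector. As the fibres are connected, it is the pull-back of a closed form on $B$, and this form has zero trace. Conversely, if $\alpha_2=\kappa\alpha_1+\pi^*\rho$ with $\rho\wedge[\omega]^{n-1}=0$, then $\rho$ contributes to none of the three integrals, and equality holds.
\end{proof}

\section{The equation on vector bundles and polarized families}

\begin{proof}[Proof of Corollary \ref{bundle}]
Write $P=h_0\,\nu$ and $h=e^{-\phi}h_0$. The equation becomes \eqref{eq1} with $\lambda=1$, $m=r-1$ and $\alpha=2\pi c_1(\cO(1))$.

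Suppose that $\mu_{\min}(E)>0$. By \cite{LZZ21}, $E$ has a Hermitian metric with positive Hermitian-Yang-Mills tensor. The curvature of the induced metric on $\cO(1)$ is admissible, so Theorem \ref{main} gives existence and uniqueness.

Conversely, suppose that a solution exists, and let $\mathcal Q$ be a torsion-free quotient of $E$ of rank $s\geq1$. Choose a smooth modification $g:B'\to B$ such that $\mathcal Q'=g^*\mathcal Q/\text{torsion}$ is locally free. Then $\PP(\mathcal Q')$ maps bimeromorphically onto a dominant subvariety $Y\subset\PP(E)$ of dimension $n+s-1$. The sheaf $\mathcal Q$ is locally free in codimension one, so $\det\mathcal Q'$ and $g^*\det\mathcal Q$ differ by an exceptional divisor. Therefore
$$\deg_\omega\mathcal Q=\int_{B'}c_1(\mathcal Q')\wedge\omega^{n-1}=\int_Yc_1(\cO(1))^s\wedge\omega^{n-1}.$$
This is positive by \eqref{easy}. Hence $\mu_{\min}(E)>0$.
\end{proof}

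\begin{proof}[Proof of Corollary \ref{canonical}]
Let $h_0$ be the metric on $K_{X/B}$ given by the K\"ahler-Einstein metrics of the fibres, and put $\chi_0=\chi_{h_0}$. For $h=e^{-\phi}h_0$, the equation is \eqref{eq1} with $\lambda=1$ and $\nu=h_0^{-1}\wedge\omega^n$. By Schumacher's formula \cite{Sch12}, for each $v\in T_bB$ we have
$$(1+\square)\,\chi_{0,H}(v,v)=|A_v|^2\quad\text{on }X_b.$$
Here $\square\geq0$ is the Laplacian of the fibre and $A_v$ is the harmonic representative of the Kodaira-Spencer class of $v$.

If the Kodaira-Spencer map vanishes identically, then $H(\chi_0)=0$. The slope of $X$ is then zero, and there is no solution. Otherwise, the maximum principle shows that $H(\chi_0)\geq0$, with strict inequality on all fibres over a nonempty open subset of $B$. By Lemma \ref{algebra}(2), every dominant subvariety has positive slope. Theorem \ref{main} now applies.
\end{proof}

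\begin{proof}[Proof of Corollary \ref{semistable}]
Normalize $\int_B\omega^n=1$. The direction ``only if'' is \cite[Theorem 1.3]{Fin24b}. For the converse, we use two facts. The Grothendieck-Riemann-Roch theorem gives $\mu(E_k)/k\to\mu_\alpha(X)/n$. By \cite[Theorems 1.5 and 1.7]{Fin24b}, the limit of $\mu_{\min}(E_k)/k$ exists and is at least $\inf_XH(\chi)/n$ for every relatively K\"ahler $\chi\in\alpha$. If $X$ has the least slope among the dominant subvarieties, Theorem \ref{main2} shows that this limit is at least $\mu_\alpha(X)/n$. Since $\mu_{\min}(E_k)\leq\mu(E_k)$, the two limits agree.
\end{proof}

\end{document}
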